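\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Env}{\operatorname{P}}
\newcommand{\MNA}{M^{\mathrm{NA}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{Complex-time Hamiltonian flows and smooth geodesic stability of K\"ahler manifolds}
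\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact K\"ahler manifold. A smooth geodesic ray of K\"ahler metrics on $X$ corresponds to a Hamiltonian flow which can be continued to a half-plane of complex times. We show that every test configuration for $X$ is approximated by such rays, and that the slopes of the K-energy converge. No symmetry of $X$ is assumed. The rays are obtained from a system of partial Legendre transforms attached to the strata of the central fiber.

When $X$ is polarized, we deduce that smooth rays are dense among all finite energy rays along which the K-energy has finite slope. It follows that $X$ carries a constant scalar curvature K\"ahler metric if and only if the K-energy grows at a uniform rate along \emph{smooth} geodesic rays. This proves the uniform version of Donaldson's geodesic stability conjecture for the class of rays in which the conjecture was posed. It was previously known for weak rays of class $C^{1,\bar1}$.
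\end{abstract}

\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a compact K\"ahler manifold and let $h$ be a smooth real function on $X$. The Hamiltonian flow of $h$ moves the K\"ahler polarization of $X$, and one may try to continue the resulting family of polarizations to complex time. As observed by Semmes and Donaldson \cite{Se,Do1}, imaginary time then parametrizes a geodesic in the space of K\"ahler metrics in the class $[\omega]$. For real-analytic data the continuation exists for a short time (see \cite{MN}). For smooth data it need not exist for any time \cite{RZ}.

On a toric manifold, every smooth convex function of the moment map has a flow which is defined for all positive imaginary times. In \cite{KMN}, Kirwin, Mour\~ao and Nunes used these flows to pass from K\"ahler quantizations to the quantization in the real polarization. The flows exist because the Legendre transform turns the geodesic equation into a linear one.

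A basic question is whether a general K\"ahler manifold has enough flows of this kind to detect its degenerations. Donaldson conjectured in \cite{Do1} that a K\"ahler class contains no constant scalar curvature K\"ahler (cscK) metric exactly when it contains an infinite geodesic ray along which the K-energy decreases. The rays in this conjecture are smooth paths of K\"ahler metrics. To our knowledge, the known constructions of such rays require a symmetry, or complex dimension one, or a degeneration of $X$ whose central fiber is smooth \cite{AT,CT}.

The theory has therefore been developed with weak solutions. In \cite{PS}, a weak ray was attached to each test configuration. These rays are $C^{1,1}$ \cite{CTW}, but in general they are not $C^2$, even on toric manifolds \cite{SZ}, and their K\"ahler forms can degenerate. (See also \cite{LV,RW3}, and \cite{Da} for a recent survey.) Chen and Cheng \cite{CC} proved Donaldson's conjecture with smooth rays replaced by rays of finite energy. Darvas and Lu \cite{DL} then showed that, for the uniform version of the criterion, weak rays with bounded Laplacian suffice.

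In this paper, we show that smooth rays suffice.

Our first result is that every test configuration for a compact K\"ahler manifold is followed by a smooth geodesic ray, up to an arbitrarily small error in its direction and in the slope of the K-energy (Theorem \ref{thm:ray}). In particular, every K-unstable class contains a ray of the kind predicted by Donaldson (Corollary \ref{cor:unstable}).

For a polarized manifold, we then approximate every finite energy ray of finite K-energy slope by smooth rays, with convergence of slopes (Theorem \ref{thm:dense}). We conclude that the existence of a cscK metric is equivalent to uniform stability along smooth rays (Theorem \ref{thm:csck}).

The construction imitates the toric one near the central fiber of a degeneration. There is usually no holomorphic torus action near a stratum of that fiber. As a substitute for the reduced K\"ahler forms, we extend K\"ahler forms from each stratum to closed $(1,1)$-forms of constant rank on a neighborhood. In codimension at least two this is an overdetermined problem, but we show in Section \ref{sec:null} that its local solutions can be glued. In Section \ref{sec:evol}, we choose the extensions to be partial Legendre transforms of one another. The geodesic is then a Legendre transform over an orthant with rounded corners.

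Several ingredients come from elsewhere. The description of Monge--Amp\`ere foliations \cite{BK} by maps into a cotangent bundle follows \cite{Se,Do2}. The gluing is an instance of Gromov's localized form of the Nash implicit function theorem \cite[\S2.3]{Gr}, here with holomorphic parameters. Legendre transforms and Monge--Amp\`ere discs around a submanifold were used by Ross and Witt Nystr\"om \cite{RW1,RW2}, and a purely symplectic analog of our system of neighborhoods appears in \cite{TMZ}. The passage from test configurations to general rays rests on the work of Li \cite{Li}.

\section{Preliminaries on geodesic rays}

\subsection{Complex-time flows and the K-energy}

We write $dd^c=\ii\partial\bar\partial$. The rank of a real $(1,1)$-form is the rank of the associated Hermitian form. Let $X$ be connected of dimension $n$, let $V=\int_X\omega^n$, and let $\mathcal H$ be the set of smooth functions $\varphi$ with $\omega_\varphi=\omega+dd^c\varphi>0$.

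A \emph{smooth geodesic ray} is a function $\varphi\in C^\infty([s_0,\infty)\times X)$ such that $\varphi_s\in\mathcal H$ and $\ddot\varphi_s=|\partial\dot\varphi_s|^2_{\omega_{\varphi_s}}$ for all $s$. The value of $s_0$ plays no role. If $t$ is a complex variable and $s=-\log|t|^2$, the equation reads
\begin{equation}\label{eq:hcma}
(\omega+dd^c\varphi)^{n+1}=0
\end{equation}
on the product of $X$ with a punctured disc. The leaves of the kernel of $\omega+dd^c\varphi$ continue the orbits of the Hamiltonian flow of $h=\dot\varphi_{s_0}$ on $(X,\omega_{\varphi_{s_0}})$ holomorphically to a half-plane \cite{Se,Do1}.

The Monge--Amp\`ere energy and the K-energy are
\begin{align}
E(\varphi)&=\frac1{(n+1)V}\sum_{k=0}^n\int_X\varphi\,\omega^k\wedge\omega_\varphi^{n-k},\nonumber\\
\M(\varphi)&=\frac1V\int_X\log\frac{\omega_\varphi^n}{\omega^n}\,\omega_\varphi^n+\bar\sigma E(\varphi)-\frac1V\sum_{k=0}^{n-1}\int_X\varphi\operatorname{Ric}(\omega)\wedge\omega^k\wedge\omega_\varphi^{n-1-k},\label{eq:K}
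\end{align}
where $\bar\sigma$ is the mean scalar curvature. The last two terms in \eqref{eq:K} are Lipschitz on $\mathcal H$ for the supremum norm, since their differentials are measures of bounded mass. The K-energy is convex along geodesics, so a ray has a \emph{slope} $\M'(\varphi)=\lim_{s\to\infty}\M(\varphi_s)/s$.

\subsection{Degenerations and test configurations}

By a \emph{degeneration} we mean a K\"ahler manifold $(\X,\Omega)$ of dimension $n+1$ with a proper holomorphic map $t$ to a disc, such that the fibers $X_t$, $t\neq0$, are smooth and
\[
\operatorname{div}t=\sum_{i\in I}b_iD_i
\]
has simple normal crossing support $D$. We also fix a holomorphic circle action, possibly trivial, which preserves $\Omega$ and $|t|$. The word \emph{invariant} refers to this action. After shrinking the disc, we may assume that all data extend over its closure.

Let $q_i\le1$ be the squared norm of the canonical section of $\mathcal O(D_i)$ for an invariant Hermitian metric. The form $c_i=-dd^c\log q_i$ extends smoothly across $D_i$, and $\log|t|^2-\sum b_i\log q_i$ is smooth. For nonempty $J\subset I$, let $D_J=\bigcap_{j\in J}D_j$. We will use the logarithmic metric
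\[
\Omega_{\log}=\Omega+\sum_{i\in I}\ii\,\partial\log q_i\wedge\bar\partial\log q_i .
\]
Where $D=\{z_0\cdots z_r=0\}$, it is comparable to $\sum_{j\le r}|dz_j/z_j|^2+\sum_{j>r}|dz_j|^2$.

A degeneration is a (smooth, dominating, K\"ahler) \emph{test configuration} for $(X,\omega)$ if it is the part over a disc of a $\C^*$-equivariant modification $(p,t):\X\to X\times\C$ which is an isomorphism over $t\ne0$, and if
\[
\Omega=p^*\omega+dd^c\psi\quad\text{on }\X\setminus D,
\]
where $\psi$ is invariant and differs by a smooth function from a real linear combination of the $\log q_i$. Here the circle rotates the factor $\C$. Restricting $\psi$ to the fibers gives a path $\psi_s\in\mathcal H$. By \cite{BHJ} in the polarized case, and by \cite{DR,SD} in general,
\begin{equation}\label{eq:slope}
\lim_{s\to\infty}\M(\psi_s)/s=\MNA(\X,\Omega),
\end{equation}
where the right-hand side is the non-Archimedean Mabuchi functional. It is an intersection number and is at most the Donaldson--Futaki invariant. By resolving and perturbing, any test configuration can be approximated by ones of this type. In particular, if $(X,[\omega])$ is K-unstable, then $\MNA<0$ for one of them.

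\section{Extending K\"ahler forms with constant rank}\label{sec:null}

In this section, we extend a family of K\"ahler forms from a submanifold to a neighborhood without increasing their rank. It is essential that an extension which is already given near a closed subset can be kept unchanged there.

\subsection{An implicit function theorem with holomorphic parameters}

Consider variables $x\in\C^m$, $\mu\in\R^k$ and $w\in\C^r$, with the circle acting diagonally on $(x,w)$. Call a function \emph{admissible} if it is smooth in $(x,\mu,w)$ and holomorphic in $w$. A \emph{triple} is an admissible equivariant map $Y=(Z,P,U)$ with values in $\C^m\times(\C^m)^*\times\C$, where the action on the last factor is trivial. Let $d_x$ be the exterior derivative in the $2m$ real variables of $x$, and set
\[
\F(Y)=P\cdot d_xZ-d_xU .
\]

\begin{lemma}\label{lem:nash}
Let $O\subset\C^m\times\R^k$ be a bounded invariant open set. Let $Y$ be a triple defined near $\overline O\times\{0\}$, and suppose that the $2m$ forms $d_xZ_a,d_xP_a$ are linearly independent over $\C$ at each point of this set. Let $\beta$ be an invariant $1$-form in $x$ with admissible coefficients, which vanishes for $w=0$ and for $(x,\mu)$ outside a compact subset of $O$. Then there is a triple $Y'$ near $\overline O\times\{0\}$ such that
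\[
\F(Y')=\F(Y)+\beta,
\]
and $Y'-Y$ vanishes for $w=0$ and for $(x,\mu)$ outside a compact subset of $O$.
\end{lemma}

\begin{proof}
Multiplying by an invariant cutoff, we may assume that $Y$ is defined for all $(x,\mu)$ and has compact support in these variables. Let $\|\cdot\|_a$ be the supremum over $|w|<\varepsilon$ of the $C^a$-norm in $(x,\mu)$. The constants below do not depend on the small number $\varepsilon$.

There is $r_0>0$ such that, if $\|\tilde Y-Y\|_1\le r_0$, the forms $d_x\tilde Z_a,d_x\tilde P_a$ are a basis over $O$ with uniformly bounded dual basis. For a $1$-form $e$ supported in $O$, define $R(\tilde Y)e=(\dot Z,\dot P,\dot U)$ pointwise by
\[
\dot P\cdot d_x\tilde Z-\dot Z\cdot d_x\tilde P=e,\qquad\dot U=\tilde P\cdot\dot Z .
\]
Then $d\F_{\tilde Y}(R(\tilde Y)e)=\dot P\cdot d_x\tilde Z+\tilde P\cdot d_x\dot Z-d_x\dot U=e$.

Fix a smooth radial function on $\C^m\times\R^k$, supported in the unit ball, with integral one and with vanishing moments of orders $1,\dots,8$. Let $T_\nu=T^{(3/2)^\nu}$, with $T$ large, and let $\Pi_\nu$ be convolution with this function rescaled to radius $1/T_\nu$. Thus $\Pi_\nu$ is uniformly bounded for each norm, and
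\[
\|\Pi_\nu v\|_{a+1}\le C_aT_\nu\|v\|_a,\qquad\|v-\Pi_\nu v\|_1\le CT_\nu^{-8}\|v\|_9 .
\]
Starting with $Y^0=Y$, put
\[
e_\nu=\F(Y)+\beta-\F(Y^\nu),\qquad v_\nu=R(Y^\nu)e_\nu,\qquad Y^{\nu+1}=Y^\nu+\Pi_\nu v_\nu,
\]
and let $N_\nu(a)=1+\|Y^\nu\|_{a+1}$. Suppose that $\|Y^\nu-Y\|_1\le r_0$, that $\|e_\nu\|_0\le1$, and that $e_\nu$ is supported in $O$. The Leibniz rule and the interpolation inequalities for $C^a$-norms give $\|e_\nu\|_a\le C_aN_\nu(a)$, and then
\begin{equation}\label{eq:tame}
\|v_\nu\|_0\le C\|e_\nu\|_0,\qquad\|v_\nu\|_a\le C_aN_\nu(a),\qquad N_{\nu+1}(a)\le C_aT_\nu N_\nu(a).
\end{equation}
The map $\F$ is quadratic, with quadratic part $\F_2(\dot Z,\dot P,\dot U)=\dot P\cdot d_x\dot Z$. Hence $e_{\nu+1}=d\F_{Y^\nu}(v_\nu-\Pi_\nu v_\nu)-\F_2(\Pi_\nu v_\nu)$, and
\begin{equation}\label{eq:err}
\|e_{\nu+1}\|_0\le CT_\nu^{-8}N_\nu(9)+CT_\nu\|e_\nu\|_0^2 .
\end{equation}

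We claim that $\|e_\nu\|_0\le T_\nu^{-3}$ and $N_\nu(9)\le T_\nu^3$ for all $\nu$, if $T$ is large and then $\varepsilon$ is small. This holds for $\nu=0$ because $\|\beta\|_0=O(\varepsilon)$. If it holds for $\nu$, then \eqref{eq:tame} and \eqref{eq:err} give
\[
\|e_{\nu+1}\|_0\le2CT_\nu^{-5}\le T_{\nu+1}^{-3},\qquad N_{\nu+1}(9)\le C_9T_\nu^4\le T_{\nu+1}^3 .
\]
The $\nu$-th step changes $Y^\nu$ by at most $CT_\nu^{-2}$ in $\|\cdot\|_1$ and enlarges supports by at most $1/T_\nu$. For large $T$, the standing assumptions therefore persist, and all corrections are supported in a fixed compact subset of $O$.

For each $a$, \eqref{eq:tame} shows that $N_\nu(a)T_\nu^{-3}$ is eventually decreasing, hence bounded. By interpolation,
\[
\|v_\nu\|_a\le C_a\|v_\nu\|_0^{2/3}\|v_\nu\|_{3a}^{1/3}\le C_a'T_\nu^{-1},
\]
so $Y^\nu$ converges in every norm to a solution $Y'$. Each step is equivariant, preserves holomorphy in $w$, and is trivial at $w=0$. By the Cauchy estimates, $Y'$ is admissible.
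\end{proof}

\subsection{Null extensions}

Let $S\subset\X$ be a compact invariant complex submanifold of dimension $m$. Let $\Omega_\mu$, $\mu\in\R^k$, be an affine family of invariant closed real $(1,1)$-forms. Let $f$ be an invariant smooth real function near $S\times\{0\}$ in $S\times\R^k$ such that $\Omega_0|_S+dd^cf(\cdot,0)>0$. The operators $\partial$ and $dd^c$ never act on the variable $\mu$.

Let $K\subset S$ be compact and invariant. A \emph{null extension of $f$ along $K$} is a germ along $K\times\{0\}$ of an invariant smooth real function $\chi$ on $\X\times\R^k$ such that $\chi=f$ on $S\times\R^k$ and $\Omega_\mu+dd^c\chi$ has constant rank $m$. This form is then semipositive near $K\times\{0\}$, because it has $m$ positive eigenvalues.

\begin{proposition}\label{prop:null}
The function $f$ has a null extension along $S$. It can be chosen to agree with any given null extension along $K$.
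\end{proposition}

\begin{proof}
Each orbit in $S$ has an invariant neighborhood with holomorphic coordinates $(x,w)\in\C^m\times\C^r$ in which the action is diagonal and $S=\{w=0\}$. At a fixed point this is the linearization theorem. Near an orbit whose stabilizer $\Gamma$ has order $d$, the manifold is the quotient by $\Gamma$ of the product of an annulus, with coordinate $\zeta$, and a linear slice, with eigencoordinates $y_a$. There we use $\zeta^d$ and the $\Gamma$-invariant monomials $\zeta^{k_a}y_a$ as coordinates.

The neighborhood can be taken Stein, with vanishing second real cohomology. After averaging, we have $\Omega_\mu=dd^c\phi$ on it, with $\phi$ invariant and affine in $\mu$. Since $S$ is compact, it suffices to extend from $K$ to $K\cup K_1$, where $K_1$ is a compact invariant subset of $S$ in such a chart.

Put $\ell(x,\mu)=\phi(x,0,\mu)+f(x,\mu)$ and $Y_0=(x,\partial\ell/\partial x,0)$. We first show that null extensions in the chart are described by triples satisfying
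\begin{equation}\label{eq:triple}
\F(Y)=\partial\ell,\qquad Y|_{w=0}=Y_0 .
\end{equation}

Let $\chi$ be a null extension and let $v=\phi+\chi$. The closed form $dd^cv$ has constant rank, so its kernel is integrable. The leaves are complex submanifolds transverse to $S$. The leaf through $(x,0)$ is a graph $w\mapsto(Z(x,\mu,w),w)$, with $Z$ admissible. Since the leaves are tangent to the kernel, the functions $\partial v/\partial x_a$ are holomorphic on them and $v$ is pluriharmonic on them. Thus $P=(\partial v/\partial x)(Z,w,\mu)$ is admissible, and
\begin{equation}\label{eq:v}
v(Z,w,\mu)=\ell(x,\mu)+2\operatorname{Re}U
\end{equation}
for a unique admissible $U$ vanishing at $w=0$. Applying $d_x$ to \eqref{eq:v} shows that $\F(Y)-\partial\ell$ is purely imaginary. Its coefficients in a real coframe are holomorphic in $w$ and vanish at $w=0$. They are therefore zero, which gives \eqref{eq:triple}.

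Conversely, let $Y$ solve \eqref{eq:triple}. For each $\mu$, the map $g(x,w)=(Z,w)$ is a diffeomorphism near $w=0$, so \eqref{eq:v} defines a smooth invariant function $v$. With $d$ denoting the differential in $(x,w)$, we have
\[
P\cdot dZ+\Big(\frac{\partial U}{\partial w}-P\cdot\frac{\partial Z}{\partial w}\Big)\cdot dw=dU+\partial\ell .
\]
The left-hand side is $g^*\alpha$ for a $(1,0)$-form $\alpha$. Taking real parts gives $2\operatorname{Re}\alpha=dv$, so $\alpha=\partial v$. Applying $d$ then gives $g^*dd^cv=dd^c\ell$. Hence $dd^cv$ has rank $m$, and $v-\phi$ is a null extension.

Now $Y_0$, regarded as independent of $w$, solves \eqref{eq:triple} near $K_1$. Let $Y_1$ be the solution near $K\cap K_1$ which comes from the given null extension. Choose an invariant cutoff $\kappa(x)$, supported where $Y_1$ is defined and equal to one near $K\cap K_1$, and set
\[
Y=Y_0+\kappa\,(Y_1-Y_0).
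\]
The error $\partial\ell-\F(Y)$ vanishes for $w=0$ and for $x$ near $K\cap K_1$. Let $\beta$ be its product with an invariant cutoff in $(x,\mu)$ which equals one near $K_1\times\{0\}$ and is supported in a small neighborhood of that set. At $w=0$, the forms $d_xZ_a,d_xP_a$ are independent because $(\partial^2\ell/\partial x_a\partial\bar x_b)$ is invertible.

Apply Lemma \ref{lem:nash}, with $O$ a neighborhood of the support of $\beta$ whose closure misses $(K\cap K_1)\times\R^k$. We obtain a solution of \eqref{eq:triple} near $K_1$ which equals $Y_1$ near $K\cap K_1$. The corresponding null extension glues with the given one to a germ along $(K\cup K_1)\times\{0\}$.
\end{proof}

\section{Complex-time evolution near a degenerate fiber}\label{sec:evol}

In this section, we construct smooth solutions of the Monge--Amp\`ere equation on a degeneration. We begin with the toric model, which is not used in the proofs.

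\begin{example}
Let $\X=\C^{n+1}$ and $t=z_0\cdots z_n$. The Euclidean potential is
\[
\sum_j|z_j|^2=\max_{\mu\ge0}\sum_j\mu_j\big(1+\log|z_j|^2-\log\mu_j\big).
\]
Put $x_j=\mu_j-\mu_0$ and $y_j=\log|z_j|^2$ for $j\ge1$. Restrict the maximum to a hypersurface $\mu_0=h(x)$ in the orthant, where $h$ is smooth and convex. The result is $\max_x\{x\cdot y-g(x)-sh(x)\}$, where $g=\sum_j(\mu_j\log\mu_j-\mu_j)$. This is the ray with symplectic potentials $g+sh$, of the kind used in \cite{KMN}. The boundary of the orthant itself corresponds to a piecewise linear $h$, as in \cite{SZ}.
\end{example}

\subsection{Partial Legendre transforms}

We will twice use the following formula. Let $\Psi(z,y)$ be smooth, with $y$ real, and let $y(z)$ be a smooth family of critical points at which $H=-\Psi_{yy}$ is positive definite. Differentiating the equation $\Psi_y=0$ gives
\begin{equation}\label{eq:hess}
dd^c\big[\Psi(z,y(z))\big]=dd^c\Psi+\ii\sum_{a,b}(H^{-1})_{ab}\,\partial\Psi_{y_a}\wedge\bar\partial\Psi_{y_b},
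\end{equation}
where $y$ is held fixed in the derivatives on the right.

For nonempty $J\subset I$ and $\mu\in\R^J$, let $\Omega_\mu=\Omega-\sum_{j\in J}\mu_jc_j$ and $\partial_j=\partial/\partial\mu_j$. A \emph{$J$-potential} along a compact invariant set $K\subset D_J$ is a germ along $K\times\{0\}$ of an invariant smooth real function $\chi$ on $\X\times\R^J$ such that
\[
\theta=\Omega_\mu+dd^c\chi
\]
is positive on $D_J$ and has constant rank $\dim D_J=n+1-|J|$.

Let $J\subset J'$, let $B=J'\setminus J$, and let $\chi$ be a $J'$-potential along $D_{J'}$. The $q_l$, $l\in B$, vanish on $D_{J'}$. By the implicit function theorem, the equations
\begin{equation}\label{eq:crit}
\mu_l=q_l\,e^{\partial_l\chi},\qquad l\in B,
\end{equation}
determine $\mu_B$ as a smooth function of $(z,\mu_J)$ near $D_{J'}\times\{0\}$. Evaluating at this solution, we define the smooth germ
\[
\T_B\chi=\chi+\sum_{l\in B}\mu_l(1-\partial_l\chi).
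\]
Away from $D$, this is the critical value in $\mu_B$ of $\chi+\sum_{l\in B}\mu_l(1+\log q_l-\log\mu_l)$. The latter function has negative definite Hessian in $\mu_B$ when $\mu_B$ is small and positive.

\begin{lemma}\label{lem:leg}
The germ $\T_B\chi$ is a $J$-potential along $D_{J'}$. If $B$ is the disjoint union of $B_1$ and $B_2$, then $\T_B\chi=\T_{B_2}\T_{B_1}\chi$.
\end{lemma}

\begin{proof}
By \eqref{eq:hess}, away from $D$ the form $\Omega_{\mu_J}+dd^c\T_B\chi$ is the sum of $\theta$ and a form of rank at most $|B|$. By continuity, its rank is at most $n+1-|J|$ everywhere. Taylor's formula gives
\[
\T_B\chi=\chi(z,\mu_J,0)+\sum_{l\in B}q_l\,e^{\partial_l\chi(z,\mu_J,0)}+\sum_{l,l'\in B}q_lq_{l'}\,r_{ll'},
\]
with $r_{ll'}$ smooth. At points of $D_{J'}$, the form therefore equals $\theta+\sum_le^{\partial_l\chi}dd^cq_l$. All the terms are semipositive. The first is positive on $TD_{J'}$, and the others have common kernel $TD_{J'}$ in $TD_J$. So the sum is positive on $TD_J$, and the rank is exactly $n+1-|J|$ nearby.

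The second statement holds away from $D$, since a critical value can be computed in two stages. It then holds everywhere by continuity.
\end{proof}

\begin{proposition}\label{prop:system}
There are $J$-potentials $\chi_J$ along $D_J$, for all nonempty $J\subset I$, such that $\chi_J=\T_{J'\setminus J}\chi_{J'}$ along $D_{J'}$ whenever $J\subset J'$.
\end{proposition}

\begin{proof}
We use descending induction on $|J|$. Let $K=\bigcup_{J'\supsetneq J}D_{J'}$. By the induction hypothesis and Lemma \ref{lem:leg}, the germs $\T_{J'\setminus J}\chi_{J'}$ and $\T_{J''\setminus J}\chi_{J''}$ agree along $D_{J'}\cap D_{J''}=D_{J'\cup J''}$. They glue to a $J$-potential $\chi$ along $K$.

On $D_J$, the function $\lambda=\gamma\sum_{i\notin J}\log q_i+C$ equals $-\infty$ exactly on $K$. For small $\gamma>0$, it satisfies $\Omega+dd^c\lambda>0$ on $D_J\setminus K$. Take a small invariant neighborhood $W$ of $K$ in $D_J$, and take $C$ so large that $\lambda>\chi(\cdot,0)+1$ near $\partial W$. A regularized maximum of $\chi(\cdot,0)$ and $\lambda$ on $W$, continued by $\lambda$ outside $W$, is an invariant K\"ahler potential $f_0$ for $\Omega|_{D_J}$. It equals $\chi(\cdot,0)$ near $K$.

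Put $f=f_0+\kappa\,(\chi(\cdot,\mu)-\chi(\cdot,0))$, where $\kappa$ is an invariant cutoff supported in $W$ and equal to one near $K$. (If $K$ is empty, put $f=0$.) Then $\chi$ is a null extension of $f$ along $K$, and Proposition \ref{prop:null} extends it to $\chi_J$.
\end{proof}

\subsection{Rounding the corners}

\begin{theorem}\label{thm:hcma}
Let $(\X,\Omega)$ be a degeneration. For every small $\delta>0$, there are constants $t_0,C>0$ and an invariant smooth function $\Phi$ on $\{0<|t|\le t_0\}$ such that
\begin{enumerate}
\item[a)] $\Omega+dd^c\Phi$ is semipositive, has rank $n$, and is positive on every fiber $X_t$;
\item[b)] $\delta\log|t|^2-C\le\Phi\le C$;
\item[c)] $\Omega+dd^c\Phi\le C\,\Omega_{\log}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix representatives of the germs in Proposition \ref{prop:system}. For $z\notin D$ and $\mu\geq0$, set
\[
\Psi_J(z,\mu)=\chi_J(z,\mu)+\sum_{j\in J}\mu_j\big(1+\log q_j(z)-\log\mu_j\big).
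\]
Then $\Omega+dd^c\Psi_J=\theta_J:=\Omega_\mu+dd^c\chi_J$, and
\begin{equation}\label{eq:dj}
\partial_j\Psi_J=\log q_j+\partial_j\chi_J-\log\mu_j .
\end{equation}
Let $\alpha_j$ be the $(1,0)$-form $\partial(\log q_j+\partial_j\chi_J)$, and let $W_J=\{q_j<\eta\text{ for all }j\in J\}$. These sets shrink to $D_J$ as $\eta\to0$. There is a constant $C_0$ such that, if we choose $\delta_1$ small and then $\eta<e^{-C_0}\delta_1$ small, the following hold on $(W_J\setminus D)\times(0,\delta_1]^J$ for every $J$.
\begin{enumerate}
\item[(i)] The form $\theta_J$ is semipositive of rank $n+1-|J|$, and $\|\chi_J\|_{C^2}\le C_0$.
\item[(ii)] The matrix $H=-(\partial_j\partial_k\Psi_J)$ satisfies $H\ge\frac12\operatorname{diag}(1/\mu_j)$.
\item[(iii)] If $J\subset J'$ and $z\in W_{J'}$, then $\Psi_J(z,\mu)$ is the maximum of $\Psi_{J'}(z,\mu,\mu')$ over $\mu'\in[0,\delta_1]^{J'\setminus J}$. The maximizer satisfies $\mu'_l\ge e^{-C_0}q_l$.
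\item[(iv)] Every $(1,0)$-vector $\xi\in\ker\theta_J$ satisfies $|\xi|_\Omega\le C_0\max_{j\in J}\sqrt{q_j}\,|\alpha_j(\xi)|$.
\end{enumerate}
Indeed, (ii) follows from \eqref{eq:dj}. Property (iii) follows from Proposition \ref{prop:system}, since the critical point \eqref{eq:crit} lies in the cube and $\Psi_{J'}$ is concave. For (iv), the seminorms $\sqrt{q_j}|\alpha_j|$ extend continuously across $D$. Along $D_J$, their common kernel is $TD_J$, which meets $\ker\theta_J$ trivially, so (iv) follows by compactness. In particular, the $\alpha_j$ form a basis of the dual of $\ker\theta_J$.

\medskip
\emph{Definition of $\Phi$.} Let $\rho$ be a smooth convex function on $[0,\infty)$ which is positive on $[0,1)$, vanishes on $[1,\infty)$, and has $\rho(1/2)=1$. For $\delta<e^{-C_0}\eta/2$, put
\[
\mathcal R(\mu)=\sum_{j\in J}\rho(\mu_j/\delta),\qquad Q_J=\{\mu\in[0,\delta_1]^J:\mathcal R(\mu)\le1\},\qquad\Phi_J(z)=\max_{Q_J}\Psi_J(z,\cdot).
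\]
The set $Q_J$ is compact and convex, and $\mu_j\ge\delta/2$ on it.

Suppose that $J\subset J'$, that $z\in W_{J'}$, and that $q_l(z)>\eta/2$ for $l\in J'\setminus J$. The projection of $Q_{J'}$ lies in $Q_J$, so (iii) gives $\Phi_{J'}(z)\le\Phi_J(z)$. The maximizer in (iii) has $\mu_l'>\delta$ and contributes nothing to $\mathcal R$, so equality holds.

Let $J(z)=\{i:q_i(z)<\eta\}$. Choose $t_0$ so that $\min_iq_i<e^{-C_0}\delta/2$ on $\{|t|\le t_0\}$, and define $\Phi(z)=\Phi_{J(z)}(z)$. This function is invariant. By the previous paragraph, $\Phi=\Phi_{J(z_0)}$ near each point $z_0$.

\medskip
\emph{Smoothness.} Fix $z$, let $J=J(z)$, and let $\mu$ be the maximizer, which is unique by (ii). If $\mu_j=\delta_1$, then $\partial_j\Psi_J<0$ by \eqref{eq:dj}, and decreasing $\mu_j$ would increase $\Psi_J$ within $Q_J$. So $\mu_j<\delta_1$ for all $j$. Increasing $\mu_j$ slightly keeps us in $Q_J$, so $\partial_j\Psi_J\le0$, and hence
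\begin{equation}\label{eq:qmu}
q_j\le e^{C_0}\mu_j .
\end{equation}
For an index with $q_j<e^{-C_0}\delta/2$, we have $\partial_j\Psi_J<0$. Therefore $\mu$ lies on the smooth hypersurface $\Sigma=\{\mathcal R=1\}$, and $d_\mu\Psi_J=\lambda\,d\mathcal R$ with $\lambda>0$. The Hessian of $-\Psi_J|_\Sigma$ at $\mu$ is the restriction to $T_\mu\Sigma$ of
\[
\tilde H=H+\lambda\,(\partial_j\partial_k\mathcal R)\ge H>0 .
\]
The maximizer depends continuously on $z$ by uniqueness, and then smoothly by the implicit function theorem. Thus $\Phi$ is smooth.

\medskip
\emph{Proof of a).} By \eqref{eq:hess}, applied in local coordinates on $\Sigma$, the Hermitian form of $\Omega+dd^c\Phi$ is
\begin{equation}\label{eq:form}
\xi\longmapsto|\xi|^2_{\theta_J}+\sup_{0\ne v\in T_\mu\Sigma\otimes\C}\frac{|\sum_jv_j\alpha_j(\xi)|^2}{\tilde H(v,\bar v)},
\end{equation}
where the second term is zero if $|J|=1$. This form is semipositive. Its kernel consists of the $\xi\in\ker\theta_J$ for which $(\alpha_j(\xi))_j$ is a complex multiple of the normal to $\Sigma$. By (iv), the kernel is a line. It is spanned by the vector $\xi$ with
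\[
\alpha_j(\xi)=a_j:=-\rho'(\mu_j/\delta)\ge0,
\]
and $a=\max_ja_j$ is positive.

If $a_j\neq0$, then $\mu_j<\delta$, and so $q_j\le e^{C_0}\delta$ by \eqref{eq:qmu}. Hence (iv) gives $|\xi|_\Omega\le C_1\sqrt\delta\,a$. Since $q_i\ge\eta$ for $i\notin J$, the form $dt/t-\sum_{j\in J}b_j\alpha_j$ has $\Omega$-norm at most $C_2$. The constants $C_1$ and $C_2$ are independent of $z$ and $\delta$. For small $\delta$, we get
\[
\Big|\frac{dt}t(\xi)\Big|\ge\sum_jb_ja_j-C_1C_2\sqrt\delta\,a>0 .
\]
The kernel is therefore transverse to the fiber, which proves a).

\medskip
\emph{Proof of b) and c).} We have $\Psi_J=\sum_j\mu_j\log q_j+O(1)$ and $q_j\le1$, so $\Phi\le C$. Since $(\delta,\dots,\delta)\in Q_J$, we also have $\Phi\ge\delta\sum_{i\in I}b_i\log q_i-C$. This gives b). By (ii) and the Cauchy--Schwarz inequality, the second term in \eqref{eq:form} is at most $2\sum_j\mu_j|\alpha_j(\xi)|^2$. Together with (i), this gives c).
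\end{proof}

\subsection{Smooth rays and the slope of the K-energy}

\begin{theorem}\label{thm:ray}
Let $(\X,\Omega)$ be a test configuration for a compact K\"ahler manifold $(X,\omega)$, with associated path $\psi_s$. For every $\varepsilon>0$, there are a smooth geodesic ray $\varphi$ in $\mathcal H$ and a constant $C$ such that
\[
\sup_X|\varphi_s-\psi_s|\le\varepsilon s+C\qquad\text{and}\qquad|\M'(\varphi)-\MNA(\X,\Omega)|\le\varepsilon .
\]
\end{theorem}

\begin{proof}
Let $\Phi$ be as in Theorem \ref{thm:hcma}, and let $\varphi=\psi+\Phi$. By invariance, $\varphi$ is a function on $[s_0,\infty)\times X$. By a), it solves \eqref{eq:hcma} and each $\varphi_s$ lies in $\mathcal H$, so it is a smooth geodesic ray. By b), $|\varphi_s-\psi_s|\le\delta s+C$. In view of \eqref{eq:slope}, it remains to show that
\begin{equation}\label{eq:compare}
|\M(\varphi_s)-\M(\psi_s)|\le C'\delta s+O(\log s),
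\end{equation}
with $C'$ independent of $\delta$. Only the first term of \eqref{eq:K} needs attention.

Let $\nu_t=\Omega_{\log}^n|_{X_t}$. In a unit polydisc where $t=\prod z_j^{b_j}$, the coordinates in this product satisfy $|t|\le|z_j|\le1$ on $X_t$. Projecting to the coordinate hyperplanes shows that $\nu_t(X_t)=O(s^n)$. By c), each of the measures $m=\omega_{\varphi_s}^n$ and $m=\omega_{\psi_s}^n$ is at most $C\nu_t$. Together with Jensen's inequality, this gives
\[
\log\frac{V}{\nu_t(X_t)}\le\frac1V\int_X\log\frac m{\nu_t}\;m\le\log C .
\]
Hence both relative entropies with respect to $\nu_t$ are $O(\log s)$.

Write $K_{\X/X\times\C}=\sum k_iD_i$ and $\tau=\ii\,dt\wedge d\bar t/|t|^2$. The form $dt/t$ is a nowhere vanishing section of the logarithmic cotangent bundle. Up to factors bounded above and below, we therefore have
\[
\Omega_{\log}^n\wedge\tau\asymp\Omega^{n+1}\prod_iq_i^{-1},\qquad p^*\omega^n\wedge\tau\asymp\Omega^{n+1}\prod_iq_i^{k_i-b_i}.
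\]
It follows that $\log(\nu_t/\omega^n)=-\sum_i(k_i+1-b_i)\log q_i+O(1)$. Finally, integration by parts on $X_t$ gives
\[
\int_{X_t}\log q_i\,\big(\omega_{\varphi_s}^n-\omega_{\psi_s}^n\big)=-\sum_{k=0}^{n-1}\int_{X_t}\Phi\,c_i\wedge\omega_{\varphi_s}^k\wedge\omega_{\psi_s}^{n-1-k}.
\]
Choose $C''$ with $\pm c_i\le C''\Omega$. The right-hand side is then at most $nC''V(\delta s+C)$ in absolute value. This proves \eqref{eq:compare}, and we conclude by taking $\delta$ small.
\end{proof}

\begin{corollary}\label{cor:unstable}
If $(X,[\omega])$ is K-unstable, there is a smooth geodesic ray in $\mathcal H$ along which the derivative of the K-energy is bounded above by a negative constant.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:ray} to a test configuration with $\MNA<0$. By convexity, the derivative of the K-energy along the ray is at most its slope.
\end{proof}

\section{Geodesic stability}

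From now on, $[\omega]=2\pi c_1(L)$ for an ample line bundle $L$. Let $(\mathcal E^1,d_1)$ be the completion of $\mathcal H$ for the Finsler norm $V^{-1}\int_X|h|\,\omega_\varphi^n$ (see \cite{Da}). A \emph{weak ray} is a plurisubharmonic geodesic ray $u_s\in\mathcal E^1$ with $u_0=0$. The chordal distance between two rays, weak or smooth, is
\[
d^\infty(u,v)=\lim_{s\to\infty}d_1(u_s,v_s)/s .
\]
The slope $\M'$ is defined for weak rays. It agrees on rays at chordal distance zero and is lower semicontinuous for $d^\infty$ \cite{CC,DL}.

\subsection{Approximation by test configurations}

We recall what we need from pluripotential theory on the Berkovich space of $X$ over the trivially valued field $\C$ \cite{BFJ,BJ1}. A \emph{model} is a smooth projective equivariant modification $\Y$ of $X\times\C$ over $t=0$ whose central fiber $\Y_0=\sum b_iD_i$ has simple normal crossings. Each $D_i$ defines a point $v_i$, which we call a \emph{vertex} of $\Y$.

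A $\Q$-divisor $F=\sum f_iD_i$ defines a continuous \emph{model function} $g$, with $g(v_i)=f_i/b_i$. It is called \emph{Fubini--Study} if $p^*L+F$ is semiample. Let $\Env(g)$ be the largest $L$-plurisubharmonic ($L$-psh) function below $g$.

Let $A$ be the log discrepancy function, and let $A_\Y$ be the model function of $K_{\Y/X\times\C}+\Y_{0,\mathrm{red}}-\Y_0$. Then $A_\Y\ge0$, and $A_\Y=A$ at the vertices of $\Y$. The functional $\MNA$ is the sum of $\Ent(\phi)=\int A\,\MA(\phi)$ and of terms which are continuous under uniform convergence. We use the following results.
\begin{enumerate}
\item[(F1)] For a model function $g$ on $\Y$, the envelope $\Env(g)$ is the uniform limit from below of the Fubini--Study functions defined by the base ideals of sufficiently divisible multiples of $p^*L+F$. In particular, it is Fubini--Study if the section ring of $p^*L+F$ is finitely generated. The measure $\MA(\Env(g))$ is carried by vertices of $\Y$ at which $\Env(g)=g$. An $L$-psh function which is at most $g$ at the vertices of $\Y$ is at most $g$ everywhere \cite{BFJ,BJ1}.
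\item[(F2)] The non-Archimedean energy $E$ is increasing and concave, with differential $\MA$. For continuous $g$ and $g'$, the derivative of $E(\Env(g+\varepsilon g'))$ at $\varepsilon=0$ is $\int g'\,\MA(\Env(g))$ \cite{BFJ,BJ1}.
\item[(F3)] Every $L$-psh function $\phi$ of finite energy determines a weak ray $u^\phi$, called maximal. If $\phi$ comes from an ample test configuration, then $u^\phi_s-\psi_s$ is uniformly bounded \cite{BBJ}. Strong convergence $\phi_k\to\phi$, and in particular uniform convergence, implies $d^\infty(u^{\phi_k},u^\phi)\to0$ \cite{BBJ,Re}.
\item[(F4)] If a weak ray $u$ has $\M'(u)<\infty$, then $u=u^\phi$ for some $\phi$ with $\MNA(\phi)\le\M'(u)$. Moreover, there are model functions $g_k$ such that $\Env(g_k)\to\phi$ strongly and $\MNA(\Env(g_k))\to\MNA(\phi)$ \cite[Theorems 1.1 and 1.7, Proposition 6.3]{Li}.
\end{enumerate}

The next lemma is a form of the regularization conjecture of Boucksom and Jonsson (see \cite{Li}). We understand that this conjecture has been proved by Trusiani \cite{Tr}, and we claim no novelty for the lemma. We include a short proof so as to depend only on published results. The idea of perturbing by the logarithmic canonical class is found in \cite{LX,DZ,BJ2}.

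\begin{lemma}\label{lem:reg}
Let $g$ be a model function on $\Y$ and let $\phi=\Env(g)$. There are Fubini--Study functions $\phi_k$, each defined by an ample divisor on some model, such that $\phi_k\to\phi$ uniformly and $\limsup_k\MNA(\phi_k)\le\MNA(\phi)$.
\end{lemma}

\begin{proof}
Fix an integer $c>0$ with $cL-K_X$ ample, and let $\varepsilon>0$ be small and rational. By (F1), there is a Fubini--Study function $\phi'$ with $\phi-\varepsilon^2\le\phi'\le\phi$. It is defined by a semiample divisor $\mathcal L'$ on a model $\Y'$ which dominates $\Y$. Put
\[
g_\varepsilon=(1-c\varepsilon)\phi'+\varepsilon A_{\Y'},\qquad\phi_\varepsilon=\Env(g_\varepsilon).
\]
Since $\Y_0'$ is principal, the divisor $p^*L+F$ attached to $g_\varepsilon$ is $\Q$-linearly equivalent to $\varepsilon$ times
\[
K_{\Y'}+\big(\Y'_{0,\mathrm{red}}-\gamma\Y'_0\big)+p^*(cL-K_X)+\frac{1-c\varepsilon}\varepsilon\,\mathcal L'
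\]
for any rational $\gamma$. For small $\gamma>0$, the second term is a klt boundary, and the last two terms are semiample. So this is, up to $\Q$-linear equivalence, the log canonical divisor of a klt pair. It is big over $\C$, and its section ring is finitely generated by \cite[Theorem 1.2]{BCHM}. Hence $\phi_\varepsilon$ is Fubini--Study.

The function $(1-c\varepsilon)\phi'$ is $L$-psh and is at most $g_\varepsilon$. At the vertices of $\Y$, we have $g_\varepsilon\le g+\varepsilon(A_\Y-cg)$. By (F1),
\begin{equation}\label{eq:sandwich}
(1-c\varepsilon)\phi'\le\phi_\varepsilon\le\Env\big(g+\varepsilon(A_\Y-cg)\big),
\end{equation}
so $\phi_\varepsilon\to\phi$ uniformly. On the support of $\MA(\phi_\varepsilon)$, we have $\varepsilon A=\phi_\varepsilon-(1-c\varepsilon)\phi'$. Using concavity of $E$, then \eqref{eq:sandwich}, and then (F2), we obtain
\begin{align*}
\varepsilon\Ent(\phi_\varepsilon)&\le E(\phi_\varepsilon)-E\big((1-c\varepsilon)\phi'\big)\\
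&\le E\big(\Env(g+\varepsilon(A_\Y-cg))\big)-E\big((1-c\varepsilon)\phi\big)+\varepsilon^2\\
&=\varepsilon\int(A_\Y-cg+c\phi)\,\MA(\phi)+o(\varepsilon).
\end{align*}
By (F1), the last integral is $\Ent(\phi)$. Thus $\limsup_{\varepsilon\to0}\MNA(\phi_\varepsilon)\le\MNA(\phi)$.

Finally, represent $\phi_\varepsilon$ by a semiample divisor on a model, and move this divisor slightly toward an ample one which also restricts to $L$. The function changes little in the supremum norm. So does $\MNA$, which is an intersection number on that model.
\end{proof}

\subsection{Density of smooth rays and cscK metrics}

\begin{theorem}\label{thm:dense}
Let $(X,L)$ be a polarized manifold and let $u$ be a weak ray with $\M'(u)<\infty$. There are smooth geodesic rays $\varphi^k$ in $\mathcal H$ such that
\[
d^\infty(\varphi^k,u)\to0\qquad\text{and}\qquad\M'(\varphi^k)\to\M'(u).
\]
\end{theorem}

\begin{proof}
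By (F4), Lemma \ref{lem:reg} and (F3), there are Fubini--Study functions $\phi_k$, defined by ample divisors $\mathcal L_k$ on models $\X_k$, such that
\[
d^\infty(u^{\phi_k},u)\to0,\qquad\limsup_k\MNA(\phi_k)\le\M'(u).
\]
The curvature of an invariant positive metric on $\mathcal L_k$ makes $\X_k$ a test configuration in our sense. Let $\varphi^k$ be given by Theorem \ref{thm:ray} with $\varepsilon=1/k$. Since $d_1$ is at most the distance in the supremum norm, (F3) gives $d^\infty(\varphi^k,u^{\phi_k})\le1/k$. Thus $d^\infty(\varphi^k,u)\to0$ and $\limsup_k\M'(\varphi^k)\le\M'(u)$. Lower semicontinuity gives convergence of the slopes.
\end{proof}

The group $G=\operatorname{Aut}_0(X)$ acts on K\"ahler forms by pullback. This induces an action by $d_1$-isometries on the potentials with $E=0$. The speed of a ray modulo $G$ is
\[
\|u\|_G=\limsup_{s\to\infty}\frac1s\,\inf_{a\in G}d_1\big(0,\;a\cdot(u_s-E(u_s))\big).
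\]
If $G$ is trivial and the ray is the imaginary-time flow of a smooth Hamiltonian $h$ of mean zero, this is the normalized $L^1$-norm of $h$.

\begin{theorem}\label{thm:csck}
For a polarized manifold $(X,L)$, the following are equivalent.
\begin{enumerate}
\item[a)] The class $2\pi c_1(L)$ contains a cscK metric.
\item[b)] There is $\gamma>0$ such that $\M'(\varphi)\ge\gamma\|\varphi\|_G$ for every smooth geodesic ray $\varphi$ in $\mathcal H$.
\end{enumerate}
\end{theorem}

\begin{proof}
If a) holds, then by \cite{BDL} there are $\gamma,C>0$ such that $\M(v)\ge\gamma\inf_{a\in G}d_1(0,a\cdot v)-C$ for all $v\in\mathcal H$ with $E(v)=0$. This gives b).

Assume b). Since $E$ is $1$-Lipschitz for $d_1$, we have $\big|\|u\|_G-\|v\|_G\big|\le2d^\infty(u,v)$. By Theorem \ref{thm:dense}, the inequality $\M'(u)\ge\gamma\|u\|_G$ holds for every weak ray of finite slope. It holds trivially for the other weak rays. This is uniform geodesic stability with respect to finite energy rays, which implies a) by \cite{CC,DL}.
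\end{proof}

\begin{remarks}\
\begin{enumerate}
\item The initial metric of each smooth ray is produced by the construction and is not prescribed. The known examples of irregular rays \cite{SZ,RW3} fix both the initial metric and the exact asymptotic direction.
\item By Theorem \ref{thm:dense}, a smooth ray of negative slope exists as soon as a weak one does. We do not settle the non-uniform form of Donaldson's conjecture in the remaining case, where there is no cscK metric and all slopes are nonnegative. In that case, we obtain smooth rays for which $\M'(\varphi)/\|\varphi\|_G$ is arbitrarily small, but not necessarily one of slope zero.
\end{enumerate}
\end{remarks}

\end{document}
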